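\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}

\def\Z{{\mathbf Z}}
\def\Q{{\mathbf Q}}
\def\R{{\mathbf R}}
\def\C{{\mathbf C}}
\def\A{{\mathbf A}}
\def\frm{\mathfrak{m}}
\def\ep{\epsilon}
\def\p{\partial}
\def\Nb{\overline{N}}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Nash blow-ups and isolated hypersurface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that iterated Nash blow-ups do not resolve isolated hypersurface
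singularities in any dimension $n\ge 3$. The counterexamples are explicit
terminal double points, starting with the compound Du Val threefold
$xy=z^6w+w^{22}$. For normalized Nash blow-ups we give counterexamples of
Brieskorn type in every dimension $n\ge 4$. We also show that, up to a
smooth factor, every singularity of a complex variety is a union of branches
of the second Nash blow-up of an isolated hypersurface singularity.
\end{abstract}

\maketitle

\section{Introduction}

This paper shows that the resolution procedure proposed by Semple and Nash
fails on isolated hypersurface singularities, and even on Gorenstein terminal
points of threefolds. The precise statement is Theorem~A. We first recall
the problem and what is known about it.

The Nash blow-up of a variety is the closure of the graph of its Gauss map.
Semple \cite{Sem54} and Nash (see \cite{Spi90}) asked whether finitely many
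Nash blow-ups always lead to a smooth variety. In a variant of the question,
each blow-up is followed by normalization. In characteristic zero, Nobile
\cite{Nob75} proved that the Nash blow-up of a singular variety is never an
isomorphism, which settles the case of curves. Normalized Nash blow-ups
resolve Du Val singularities by \cite{GS82}, and all complex surfaces by the
work of Hironaka and Spivakovsky \cite{Hir83,Spi90}.

Castillo, Duarte, Leyton-\'Alvarez and Liendo discovered that both procedures
can fail in dimension at least four \cite{CDLL26}, and that the one without
normalization can fail in dimension three \cite{CDLL25a}. Their computer
searches also produced counterexamples among cyclic quotients and among
binomial hypersurfaces with non-isolated singularities
\cite{CDLL25a,CDLL25b}. All these varieties are toric. They leave open the
case of isolated hypersurface singularities, where the Nash blow-up is the
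blow-up of a Jacobian ideal of finite colength. Indeed, in dimension at least
three the only toric singularity of this kind is the threefold node.

We answer the question for this class in the negative.

\begin{thmA}
Let $n\ge 3$ and $L\ge 22$. Every iterated Nash blow-up of the
$n$-dimensional hypersurface
\[
xy+v_1^2+\dots+v_{n-3}^2=z^6w+w^L
\]
is singular.
\end{thmA}

These hypersurfaces are weighted homogeneous and have one singular point,
which is a terminal double point. For $n=3$ it is of type $cA_6$. So the
procedure already breaks down on the singularities of three-dimensional
minimal models.

For the normalized procedure one can take a sum of powers.

\begin{thmB}
Let $n\ge 4$. Every iterated normalized Nash blow-up of the $n$-dimensional
Brieskorn hypersurface
\[
y^{26}+x_0^{26}+x_1^{13}+x_2^{10}+x_3^4+x_4^2+\dots+x_{n-1}^2=0
\]
is singular.
\end{thmB}

There are no squares in this equation when $n=4$, and the singularity is
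terminal when $n\ge 6$. The two theorems cover all the dimensions in which
the papers cited above give counterexamples of any kind. We do not treat
surfaces in $\A^3$ without normalization, nor threefolds in $\A^4$ with
normalization.

\medskip

Both proofs locate one of the recurrent toric singularities of
\cite{CDLL25a,CDLL26} inside the tower of blow-ups of a hypersurface that is
not toric. For Theorem~B we pass through a simplicial toric singularity,
which appears after one step. For Theorem~A we perturb the binomial
$xy=z^6w$, which is singular along the $w$-axis. The term $w^L$ changes the
Jacobian ideal and its blow-up, however large $L$ is. On a suitable chart of
the fourth Nash blow-up of the binomial, though, everything over the $w$-axis
lies over the origin. A high power of $w$ then absorbs all the denominators
produced by differentiation, and the germ of this chart survives the
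perturbation.

The same principle applies with no torus action. It shows that the iterated
Nash blow-ups of isolated hypersurface singularities can be arbitrarily
singular.

\begin{thmC}
Let $z$ be a singular point of a variety $Z$. Then there are an integer $r$,
an isolated hypersurface singularity $(X,0)$, and a point over $0$ of the
second iterated Nash blow-up of $X$, at which a union of analytic branches is
isomorphic to $(Z\times\A^r,(z,0))$.
\end{thmC}

The ground field is $\C$. Varieties are reduced and irreducible, points are
closed, and germs are complex analytic.

\section{Charts}
\label{s:charts}

Here we collect the elementary properties of Nash blow-ups used in the
proofs.

\subsection{The Nash tower}

Let $Y$ be a variety, or a reduced complex space of pure dimension. We write
$N(Y)$ for its Nash blow-up, $\Nb(Y)$ for the normalization of $N(Y)$, and
$N^k(Y)$ and $\Nb{}^k(Y)$ for the iterates. These constructions commute with
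analytification, with local isomorphisms, and with taking the product with a
smooth variety. If $W\subset Y$ is a union of irreducible components, then so
is $N(W)\subset N(Y)$; compare Section~2.2 of \cite{dFD14}.

\begin{defi}
A germ $(W,o)$ is \emph{persistent} if $N^k(W)$ has a singular point over $o$
for every $k\ge 0$. It \emph{occurs} on $Y$ at a point $y$ if it is
isomorphic to a union of branches of $(Y,y)$.
\end{defi}

The product of a persistent germ with a smooth germ is persistent.

\begin{lem}
\label{l:occurs}
Let $\iota\colon (W,o)\to (Y,y)$ be a map of reduced germs of the same pure
dimension, such that $\iota^*\frm_y$ generates $\frm_o$. Then $(W,o)$ occurs
on $Y$ at $y$. If $(W,o)$ is persistent, then so is $(Y,y)$.
\end{lem}

\begin{proof}
The map $\iota$ is a closed embedding of germs. By the assumption on
dimensions its image is a union of branches. After shrinking, $N^k(W)$ is
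therefore a union of components of $N^k(Y)$. If $N^k(Y)$ is smooth at a point
of $N^k(W)$, then the two spaces agree near that point, so $N^k(W)$ is smooth
there too.
\end{proof}

\subsection{Affine charts}

Let $Y$ be an affine variety of dimension $n$, and let $u=(u_1,\dots,u_n)$ be
algebraically independent regular functions on $Y$. They determine
derivations $\p/\p u_i$ of the function field. Given generators $g_1,\dots,g_e$
of $\C[Y]$, we set
\[
Y^u:=\Spec\C\big[\,g_j,\ \p g_j/\p u_i\ :\ 1\le i\le n,\ 1\le j\le e\,\big].
\]
By the Leibniz rule, this does not depend on the generators.

\begin{lem}
\label{l:chart}
The variety $Y^u$ is an open subset of $N(Y)$.
\end{lem}

\begin{proof}
Embed $Y$ in $\A^n\times\A^e$ by $(u,g)$. The $n$-planes that project
isomorphically to $\A^n$ are the graphs of $e\times n$ matrices, and they
form an open cell of the Grassmannian. In this cell the Gauss map is the
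matrix $(\p g_j/\p u_i)$, and the closure of its graph is $Y^u$.
\end{proof}

\subsection{The toric case}

Let $S$ be a finitely generated semigroup that generates a lattice $M$. We
write $U_S=\Spec\C[S]$, and $\chi^a$ for the monomial with exponent $a\in M$.
The semigroup generated by a set $G$ is denoted by $\langle G\rangle$. If $S$
is pointed, that is, if $S\cap -S=0$, then $U_S$ has a unique torus fixed
point.

Let $B\subset S$ be a basis of $M_\Q$, and let $a_b$, for $b\in B$, be the
coordinates of a vector $a$. For $u=(\chi^b)_{b\in B}$ we have
$\p\chi^a/\p\chi^b=a_b\chi^{a-b}$. So if $S=\langle G\rangle$, then
$(U_S)^u=U_{S^B}$, where
\begin{equation}
\label{eq:chart}
S^B:=\big\langle\, B,\ a-b\ :\ a\in G,\ b\in B,\ a_b\ne 0\,\big\rangle\supset S.
\end{equation}
This is the usual description of toric Nash blow-ups, see
\cite{GS77,GM12,GPT14}.

\begin{rmk}
\label{r:omit}
Call a vector \emph{full} if none of its coordinates in $B$ vanishes. If
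$a,a'\in G$ are full and $b\in B$, then a further generator of the form
$a+a'-b$ can be left out of \eqref{eq:chart}, because
$a+a'-b-b'=(a-b)+(a'-b')$ for all $b'\in B$.
\end{rmk}

\section{Terminal singularities}
\label{s:terminal}

This section contains the proof of Theorem~A. The semigroup in the first
subsection is that of \cite{CDLL25a}, written in other coordinates. Its
recurrence is proved there, and its appearance in the tower of $xy=z^6w$ is
reported there as the outcome of a computer search. We prove both facts by
hand, since the perturbation argument needs the explicit charts.

\subsection{A recurrent semigroup}

Given an ordered basis $B=(m_1,m_2,m_3)$ of $\Q^3$, we put
\[
\psi=\tfrac13m_1+\tfrac13m_2+2m_3,\qquad \alpha=\psi-m_1,\qquad
\beta=\psi-m_3,\qquad p_{ij}=\psi-m_i-m_j,
\]
and consider the semigroups
\[
S(B):=\langle B,\ \alpha,\ \beta,\ 2\beta-m_1\rangle,\qquad
J(B):=\langle B,\ p_{ij}\ :\ 1\le i\le j\le 3\rangle.
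\]
Up to isomorphism they do not depend on $B$. We also put
\[
d_j=m_1-m_j,\qquad q_{ij}=m_i-p_{1j}=m_1+m_i+m_j-\psi,
\]
and
\[
B^*=(p_{11},p_{12},p_{13}),\qquad B'=(q_{22},p_{11},d_3).
\]

\begin{prop}
\label{p:loop}
The triples $B^*$ and $B'$ are bases, and
\[
\big(S(B)^B\big)^{B^*}=J(B)^{B^*}=S(B')
=\langle p_{11},d_2,d_3,q_{22},q_{23},q_{33}\rangle .
\]
The semigroup $S(B)$ is pointed, and the germ of $U_{S(B)}$ at its fixed
point is persistent.
\end{prop}

\begin{proof}
The vectors $\alpha$ and $\beta$ are full in $B$. By Remark~\ref{r:omit},
$S(B)^B$ is generated by $B$ and all the $p_{ij}$ except $p_{22}$.

We have $\alpha=-p_{11}+\frac12p_{12}+3p_{13}$ and $m_j=\alpha-p_{1j}$. Hence
$B^*$ is a basis and each $m_j$ is full in it. When we apply \eqref{eq:chart}
with the basis $B^*$, the $m_j$ thus contribute all the $q_{ij}$. The
generator $p_{23}=p_{12}+p_{13}-p_{11}$ contributes $d_2$, $d_3$ and
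$d_2+d_3$. For $j=2,3$, the generator $p_{jj}=2p_{1j}-p_{11}$ contributes
only $d_j$ and $2d_j$. Since $p_{1j}=p_{11}+d_j$ and $q_{1j}=q_{2j}+d_2$, both
$(S(B)^B)^{B^*}$ and $J(B)^{B^*}$ are generated by the six vectors in the
statement.

Let $\psi'=q_{22}+d_2=q_{23}+d_3=2m_1+m_2-\psi$. Then
\[
3\psi'=5m_1+2m_2-6m_3=q_{22}+p_{11}+6d_3 .
\]
The six vectors are the members of $B'$ together with $d_2=\psi'-q_{22}$,
$q_{23}=\psi'-d_3$ and $q_{33}=2q_{23}-q_{22}$. It follows that $B'$ spans
$\Q^3$ and that the six vectors generate $S(B')$.

The sum of the coordinates in $B$ takes the values
$1,1,1,\frac53,\frac53,\frac73$ on the generators of $S(B)$. So $S(B)$ is
pointed, and its first five generators are indecomposable. The threefold
$U_{S(B)}$ is therefore singular at its fixed point. Finally, $U_{S(B')}$ is
open in $N^2(U_{S(B)})$, it is isomorphic to $U_{S(B)}$, and its fixed point
lies over that of $U_{S(B)}$. Iterating, we get singular points over the
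fixed point at all even levels of the tower, and hence at all levels.
\end{proof}

\subsection{A binomial hypersurface}

Let $M$ be the lattice with basis $\xi,\zeta,\omega$, the exponents of
$x,z,w$, and let $\eta=6\zeta+\omega-\xi$. The hypersurface $xy=z^6w$ is the
toric variety of $S_0=\langle\xi,\eta,\zeta,\omega\rangle$. We set
\[
B_0=(\xi,\omega,\zeta),\qquad B_1=(\eta-\xi,\omega,\zeta),\qquad
B_2=(2\xi-\eta,\omega,\zeta),\qquad B_3=B_2^*,
\]
and use the notation of the previous subsection for $B=B_2$. Thus
$m_1=2\xi-\eta$, $m_2=\omega$, $m_3=\zeta$ and $\psi=\xi$.

\begin{lem}
\label{l:binomial}
The semigroups $S_{j+1}:=S_j^{B_j}$ are defined for $0\le j\le 3$, and
$S_4=S(B_2')$.
\end{lem}

\begin{proof}
Since $\eta$ is full in $B_0$, we have
\[
S_1=\langle \xi,\omega,\zeta,\eta-\xi,\eta-\omega,\eta-\zeta\rangle
=\langle B_1,\ \eta-b\ :\ b\in B_1\rangle .
\]
In the basis $B_1$ the coordinates of $\eta$ are $(\frac12,\frac12,3)$, so
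the three vectors $\eta-b$ are full. Hence $S_2$ is generated by $B_1$ and
the vectors $\eta-b-b'$ with $b,b'\in B_1$. These nine generators are the
members of $B_2$, the vectors $\xi-b$ with $b\in B_2$, and the vectors
\[
\eta-b-b'=(\xi-b)+(\xi-b')-m_1,\qquad b,b'\in\{\omega,\zeta\}.
\]
In the basis $B_2$ the coordinates of $\xi$ are $(\frac13,\frac13,2)$, so the
vectors $\xi-b$ are full. Remark~\ref{r:omit} gives $S_3=J(B_2)$, and
Proposition~\ref{p:loop} gives $S_4=S(B_2')$.
\end{proof}

We write $a\preceq a'$ if $a'-a\in S_4$. The next lemma says that powers of
$w$ clear all the denominators met in these four steps.

\begin{lem}
\label{l:bounds}
We have $\zeta\preceq 2\omega$. If $b_j\in B_j\cup\{0\}$ for $0\le j\le 3$,
then
\[
b_0+b_1+b_2+b_3\preceq 9\omega.
\]
\end{lem}

\begin{proof}
By the definition of the $q_{ij}$,
\[
\omega=q_{22}+p_{11}+d_2=q_{23}+p_{11}+d_3,\qquad \zeta=q_{23}+p_{11}+d_2 .
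\]
Hence $2\omega-\zeta=q_{22}+p_{11}+d_3\in S_4$. The same formulas give
$d_2\preceq\omega$ and $p_{1j}\preceq\omega$ for all $j$. It follows that
\[
m_1=\omega+d_2\preceq2\omega,\qquad \eta-\xi=\omega+p_{12}\preceq 2\omega,
\qquad \xi=m_1+(\eta-\xi)\preceq4\omega .
\]
So the members of $B_0,B_1,B_2,B_3$ are bounded by
$4\omega,2\omega,2\omega,\omega$, respectively.
\end{proof}

\subsection{Perturbation}

Fix $L\ge 22$, and let $X\subset\A^4$ be the hypersurface $xy=z^6w+w^L$. Let
$o$ be the fixed point of $U_{S_4}$.

\begin{thm}
\label{t:threefold}
The germ $(U_{S_4},o)$ occurs on $N^4(X)$ at a point over the origin. In
particular, $(X,0)$ is persistent.
\end{thm}

\begin{proof}
The varieties $X$ and $U_{S_4}$ have the same function field $\C(x,z,w)$. On
$X$ we have
\[
y=\chi^\eta(1+\ep),\qquad\text{where}\quad \ep=w^{L-1}/z^6 .
\]
Let $(R,\frm)$ be the algebraic local ring of $U_{S_4}$ at $o$, and let
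$I=\ep R$. Since $6\zeta\preceq12\omega$ and $L-1\ge21$, we have
\begin{equation}
\label{eq:I}
I\subset w^9R\subset\frm .
\end{equation}
The torus invariant derivations preserve $R$. They also preserve $I$, because
$\ep$ is a monomial.

\begin{claim}
\label{cl:perturb}
For $0\le j\le4$ there is an affine open set $Y_j\subset N^j(X)$ whose ring
is generated by finitely many functions
\begin{equation}
\label{eq:gens}
g=\chi^a(c+h),\qquad c\in\C,\quad h\in I,
\end{equation}
with the following properties.
\begin{enumerate}
\item Each exponent $a$ lies in $S_0-(b_0+\dots+b_{j-1})$ for some
$b_i\in B_i\cup\{0\}$.
\item The exponents $a$ for which $c\neq0$ generate $S_j$.
\end{enumerate}
\end{claim}

For $j=0$ we take $Y_0=X$ with the generators $x,y,z,w$. Suppose that $Y_j$
has been constructed and that $j\le3$. By (2), for each $b\in B_j$ a scalar
multiple of a product of generators has the form
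\[
u_b=\chi^b(1+h_b),\qquad h_b\in I .
\]
For $j=0$ we take these functions to be $x,w,z$. Let $\theta_b$ be the
invariant derivation given by $\theta_b\chi^a=a_b\chi^a$, where coordinates
refer to $B_j$. The matrix $(\theta_b(u_{b'})/u_{b'})$ has entries in $R$ and
is congruent to the identity modulo $I$. Hence the $u_b$ are algebraically
independent, and by inverting the matrix we find
\[
u_b\frac{\p}{\p u_b}\in\theta_b+\sum_{b'\in B_j}I\,\theta_{b'} .
\]
For a generator $g$ as in \eqref{eq:gens} this gives
\[
\p g/\p u_b=\chi^{a-b}(ca_b+h')\qquad\text{for some } h'\in I .
\]
We set $Y_{j+1}=Y_j^u$ and add these derivatives to the list of generators.
Property (1) is clear, and (2) follows from \eqref{eq:chart}. This proves the
claim.

Consider now the generators of $\C[Y_4]$. By (1), Lemma~\ref{l:bounds} and
\eqref{eq:I}, we have $\chi^ah\in R$ for each of them. By (2) we also have
$c\chi^a\in R$. So $\C[Y_4]\subset R$, and the birational map
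$U_{S_4}\dashrightarrow Y_4$ is regular at $o$. The generators with $c\ne0$
and $a\ne0$ are unit multiples in $R$ of monomials that generate $\frm$.
Lemma~\ref{l:occurs} therefore applies. The image of $o$ lies over the
origin, since $x,y,z,w\in\frm$. The germ $(U_{S_4},o)$ is persistent by
Proposition~\ref{p:loop} and Lemma~\ref{l:binomial}, and the last assertion
follows.
\end{proof}

\subsection{Higher dimensions}

Adding squares to the equation multiplies the first chart by an affine space.

\begin{proof}[Proof of Theorem~A]
Let $r=n-3$ and $P=z^6w+w^L$, and let $X_n$ be the hypersurface in the
statement. On $X_n$ we have $y=(P-\sum v_i^2)/x$. The derivatives of $y$ with
respect to $u=(x,z,w,v_1,\dots,v_r)$ are $-y/x$, $P_z/x$, $P_w/x$ and
$-2v_i/x$. Put $t_i=v_i/x$. Since $y/x=P/x^2-\sum t_i^2$, the ring of $X_n^u$
is
\[
\C\big[x,\,z,\,w,\,P/x^2,\,P_z/x,\,P_w/x\big][t_1,\dots,t_r].
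\]
Thus $X_n^u\cong Y_1\times\A^r$, where $Y_1$ is the chart in
Claim~\ref{cl:perturb}. By the proof of Theorem~\ref{t:threefold}, the germ
of $Y_1$ at the image of $o$ is persistent. Hence $N(X_n)$ has a persistent
germ as well.
\end{proof}

\begin{rmk}
The origin is the only singular point of $X_n$, since it is the only singular
point of the curve $P=0$. An isolated hypersurface singularity of dimension
at least three whose quadratic part has rank at least two is terminal. In
dimension three it is an isolated $cA$ point, and Corollary~5.38 of
\cite{KM98} applies. In higher dimensions one takes general hyperplane
sections through the point and uses inversion of adjunction, Theorem~5.50 of
\cite{KM98}. This accounts for the assertions on terminality made in the
introduction.
\end{rmk}

\section{Brieskorn singularities}
\label{s:Brieskorn}

We turn to normalized Nash blow-ups. For a rational polyhedral cone
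$C\subset M_\R$ of full dimension, we write $U_C$ for $U_{C\cap M}$. If
$B\subset C\cap M$ is a basis of $M_\Q$, we let $C^B$ be the cone spanned by
$(C\cap M)^B$. Then $U_{C^B}$ is an open subset of $\Nb(U_C)$.

\subsection{The first normalized blow-up}

When the two largest exponents of a Brieskorn polynomial agree, a toric
singularity appears after one step.

\begin{prop}
\label{p:Brieskorn}
Let $n\ge2$ and $2\le d_1,\dots,d_{n-1}<d$, and let $X$ be the hypersurface
\[
y^d+x_0^d+x_1^{d_1}+\dots+x_{n-1}^{d_{n-1}}=0 .
\]
Let $M=\Z^n$, and let
\[
\Gamma=\Big\{\,(b_0,\dots,b_{n-1})\in\R^n\ :\ b_1,\dots,b_{n-1}\ge0,\quad
b_0+\sum_{i\ge1}\frac{d-1}{d_i-1}\,b_i\ge0\,\Big\}.
\]
Then an open subset of $\Nb(X)$ has an \'etale map to $U_\Gamma$ whose image
contains the fixed point.
\end{prop}

\begin{proof}
We identify $M$ with the lattice of monomials in $x_0,\dots,x_{n-1}$. The
cone $\Gamma$ is spanned by the exponents of $x_0$ and of the monomials
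$x_i^{d_i-1}/x_0^{d-1}$. The chart of $N(X)$ defined by $x_0,\dots,x_{n-1}$
has ring
\[
\C[X]\big[\,(x_0/y)^{d-1},\ x_i^{d_i-1}/y^{d-1}\ :\ i\ge1\,\big].
\]
Let $A$ be its normalization, and let $t=y/x_0$. Then $t^{-1}\in A$, so
$A[t]$ is the ring of an open subset of $\Nb(X)$. It is normal and contains
$x_0$ and the $x_i^{d_i-1}/x_0^{d-1}$. Hence it contains
$A':=\C[U_\Gamma][t,t^{-1}]$.

The equation of $X$ reads $t^d+G=0$, where $G=1+\sum_{i\ge1}x_i^{d_i}/x_0^d$.
Since $d_i<d$, we have $d_i(d-1)/(d_i-1)>d$. So $G$ is regular on $U_\Gamma$
and takes the value $1$ at the fixed point. As $t$ has degree $d$ over
$\C(x_0,\dots,x_{n-1})$, we obtain
\[
A'\cong\C[U_\Gamma][1/G][T]/(T^d+G),
\]
which is finite and \'etale over $\C[U_\Gamma][1/G]$. In particular $A'$ is
normal. It contains $t$ and the ring of the chart, so $A'=A[t]$.
\end{proof}

\subsection{A simplicial cone}

Let $E=(e_1,e_2,e_3,e_4)$ be the standard basis of $M=\Z^4$, and let
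\[
p=(2,3,-2,-1),\qquad q=(-1,0,1,1).
\]
Let $D$ be the cone spanned by $E$, $p$ and $q$. Up to a change of basis,
this is the cone of \cite{CDLL26}. It is contained in the simplicial cone
\[
C=\{\,a\in\R^4 : a_2\ge0,\ \ 3a_2+4a_3\ge0,\ \ a_2+3a_4\ge0,\ \
3a_1+2a_3+2a_4\ge0\,\}.
\]
We show that the extra lattice points of $C$ have no effect on the chart
defined by $E$. Let $K$ be the cone spanned by
\[
e_1,\quad q-e_3,\quad q-e_4,\quad p-e_2,\quad p-e_3,\quad p-e_4 .
\]

\begin{prop}
\label{p:cone}
We have $C^E=D^E=K$, and $U_K\cong U_D$. Consequently, $\Nb{}^k(U_C)$ has a
singular point over the fixed point of $U_C$ for every $k$.
\end{prop}

\begin{proof}
The inclusions $K\subset D^E\subset C^E$ follow from \eqref{eq:chart}. The
table lists six linear forms and their values on the generators of $K$.
\[
\begin{array}{l|cccccc}
 & e_1 & q-e_3 & q-e_4 & p-e_2 & p-e_3 & p-e_4\\ \hline
\ell_1=a_2 & 0&0&0&2&3&3\\
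\ell_2=a_2+a_3 & 0&0&1&0&0&1\\
\ell_3=2a_2+3a_4 & 0&3&0&1&3&0\\
\ell_4=2a_2+a_3+2a_4 & 0&2&1&0&1&0\\
\ell_5=a_1+2a_2+2a_3+2a_4 & 1&1&1&0&0&0\\
\ell_6=3a_1+2a_2+3a_3+3a_4 & 3&0&0&1&0&0
\end{array}
\]
On a cross-section of $K$ these forms cut out four triangles and two
quadrilaterals, and each edge of these polygons belongs to two of them. So
they give all the facets, and $K=\{\ell_1,\dots,\ell_6\ge0\}$. In particular
$E\subset K$. To prove $C^E\subset K$, we must check that
\begin{equation}
\label{eq:check}
\ell_j(a)\ge\ell_j(e_i)\qquad\text{for all $j$, whenever $a\in C\cap M$ and
$a_i\neq0$.}
\end{equation}
The largest coefficients of $\ell_1,\dots,\ell_6$ are $1,1,3,2,2,3$, and
\eqref{eq:check} holds for $\ell_j$ as soon as $\ell_j(a)$ reaches the
corresponding number. Put $\tau=a_3+a_4$. The last inequality defining $C$
gives
\[
\ell_5(a)\ge2a_2+\tfrac43\tau,\qquad \ell_6(a)\ge 2a_2+\tau .
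\]

Suppose that $a_2\ge3$. From $a_3\ge-\frac34a_2$ and $a_4\ge-\frac13a_2$ we
see that the $\ell_j(a)$ are at least
\[
a_2,\quad \tfrac14a_2,\quad a_2,\quad \tfrac7{12}a_2,\quad \tfrac59a_2,\quad
\tfrac{11}{12}a_2 .
\]
Since they are integers, \eqref{eq:check} follows.

Suppose that $a_2\le2$. Then $a_4\ge0$, and either $a_3\ge0$ or
$(a_2,a_3)=(2,-1)$. In the second case the $\ell_j(a)$ are at least
$2,1,4,3,\frac83,3$, which suffices. So assume that $a_2,a_3,a_4\ge0$. All
the forms have non-negative coefficients. Hence \eqref{eq:check} holds for
$\ell_1,\dots,\ell_4$, which do not involve $a_1$, and it holds for $\ell_5$
and $\ell_6$ if $a_1\ge0$. If $a_1<0$, then $\tau\ge2$ and $\ell_5(a)>2$. In
that case $\ell_6(a)\ge4$ when $a_2>0$, and $\ell_6(a)$ is a positive
multiple of $3$ when $a_2=0$. This proves $C^E=D^E=K$.

The linear map
\[
e_1\mapsto q-e_4,\qquad e_2\mapsto p-e_2,\qquad e_3\mapsto p-e_4,\qquad
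e_4\mapsto q-e_3
\]
is unimodular and sends $p$ to $e_1$ and $q$ to $p-e_3$. It therefore
carries $D$ onto $K$. So every $\Nb{}^k(U_C)$ with $k\ge1$ has a toric chart
isomorphic to $U_K$. The fixed point of this chart lies over that of $U_C$,
and it is singular because $K$ is not simplicial.
\end{proof}

\begin{proof}[Proof of Theorem~B]
Suppose first that $n=4$. For $d=26$ and $(d_1,d_2,d_3)=(13,10,4)$, the cone
$\Gamma$ of Proposition~\ref{p:Brieskorn} is given by
\[
b_1,b_2,b_3\ge0,\qquad 36b_0+75b_1+100b_2+300b_3\ge0 .
\]
Make the substitution
\begin{align*}
b_0&=-25a_1-9a_2-25a_3-25a_4, & b_1&=3a_2+4a_3,\\
b_2&=a_2+3a_4, & b_3&=3a_1+2a_3+2a_4 .
\end{align*}
Then $36b_0+75b_1+100b_2+300b_3=a_2$. The forms $a_2,b_1,b_2,b_3$ have
determinant $\pm36$, so the substitution is unimodular. It identifies
$\Gamma$ with $C$, and the theorem follows from
Propositions~\ref{p:Brieskorn} and~\ref{p:cone}.

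If $n>4$, then $d_i=2$ for $i\ge4$. Replacing $b_0$ by
$b_0+25\sum_{i\ge4}b_i$ shows that $U_\Gamma\cong U_C\times\A^{n-4}$, and we
conclude in the same way.
\end{proof}

\section{Arbitrary singularities}
\label{s:arbitrary}

In this last section we prove Theorem~C. We parametrize a hypersurface in
such a way that its second derivatives recover a prescribed germ, and then
perturb its equation.

\subsection{Isolating the singular point}

The following lemma takes the place of Claim~\ref{cl:perturb}. The way the
perturbed equation is solved goes back to Tougeron \cite{Tou68}.

\begin{lem}
\label{l:isolate}
Let $W$ be an affine variety of dimension $n\ge2$ with ring $A$. Let
$s\in A$ be a non-zero function vanishing at a point $o$, and let
$W_s=\{s\neq0\}$. Let $\phi_1,\dots,\phi_n,\Psi\in sA$, and assume the
following.
\begin{enumerate}
\item The map $\phi\colon W_s\to\A^n$ is \'etale.
\item The derivatives of $\Psi$ of order at most two with respect to $\phi$
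belong to $A$, and some of them generate the maximal ideal of $o$.
\item There is a polynomial $f(x_1,\dots,x_n,T)$ with $f(\phi,\Psi)=0$, such
that $\delta:=f_T(\phi,\Psi)$ has no zeros on $W_s$ near $o$.
\end{enumerate}
Then there is a hypersurface $X\subset\A^{n+1}$, smooth away from the origin,
such that $(W,o)$ occurs on $N^2(X)$ at a point over the origin.
\end{lem}

\begin{proof}
Let $(R,\frm)$ be the analytic local ring of $W$ at $o$. By (1), the
derivations $\p/\p\phi_i$ become regular on $W$ after multiplication by a
power of $s$. So there is a $c\ge 0$ such that they map $s^aR$ into
$s^{a-c}R$ for all $a$. By (3) and the Nullstellensatz, $s^\nu\in\delta R$
for some $\nu\ge1$. Let $L=2\nu+2c+2$, let $g$ be a general linear
combination of $x_1^L,\dots,x_n^L,T^L$, and put $F=f+g$. By Bertini's theorem
the scheme $F=0$ is smooth away from the origin, and hence normal. Let $X$ be
its component through the origin.

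Since $s$ divides $\Psi$ and the $\phi_i$, Taylor's formula gives
\[
F(\phi,\Psi+s\delta\ep)=s\delta^2\big(\ep+\ep^2P(\ep)+s^{2c+1}Q(\ep)\big)
\]
for some $P,Q\in R[\ep]$. As $R$ is henselian, the expression in parentheses
has a root $\ep\in\frm$. This root lies in $s^{2c+1}R$, because
$1+\ep P(\ep)$ is a unit. Put $\Psi'=\Psi+s\delta\ep$. Then
$F(\phi,\Psi')=0$, and $F_T(\phi,\Psi')$ is a unit multiple of $\delta$.

Thus $(\phi,\Psi')$ maps $(W,o)$ to $(X,0)$. On $W_s$ this map is a local
isomorphism into the locus where $X$ is smooth with local coordinates
$x=(x_1,\dots,x_n)$. The derivatives of $\Psi'-\Psi$ of order at most two lie
in $s^2R\subset\frm^2$. By (2), the derivatives of $\Psi'$ of order at most
two therefore lie in $R$, and some of them generate $\frm$. Together with
$\phi$, they are the pull-backs of generators of the ring of the chart
$(X^x)^x\subset N^2(X)$. So the map lifts to this chart, and
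Lemma~\ref{l:occurs} applies.
\end{proof}

\subsection{Prescribing the second derivatives}

It remains to construct data as in the lemma on the product of $Z$ with an
affine space.

\begin{proof}[Proof of Theorem~C]
We may assume that $Z$ is affine, say of dimension $m$. Choose a finite
surjective map $y=(y_1,\dots,y_m)\colon Z\to\A^m$, and a primitive element
$\rho\in\C[Z]$ of the corresponding field extension. Let $\Delta\in\C[y]$ be
the discriminant of its minimal polynomial. Over $\Delta\ne0$ the map $y$ is
\'etale, and $\rho$ separates the points of each fiber. Let $u$ be a new
variable, and let $g_2,\dots,g_e$ generate the maximal ideal of $(z,0)$ in
$\C[Z][u]$. We set
\[
A=\C[Z][u,t_1,\dots,t_e],\qquad W=\Spec A,\qquad o=(z,0),\qquad s=u\,\Delta(y).
\]
On $W_s$ the functions $(y,s,t)$ are \'etale coordinates. Choose $c\ge2$ such
that the associated derivations $\p_{y_i}$ and $\p_s$ map $s^aA$ into
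$s^{a-c+1}A$ for all $a$, and let $k=2c$. We take as components of $\phi$ the
functions
\[
x_0=s,\qquad x_i=sy_i\quad(1\le i\le m),\qquad v_j=s^kt_j\quad(1\le j\le e),
\]
and we put
\[
\Psi=s^k\rho+s^{2k}G,\qquad
G=\tfrac16\sum_{j=1}^e t_j^3+\sum_{j=2}^e g_jt_1t_j .
\]
We check the three conditions of Lemma~\ref{l:isolate}. The first one is
clear.

For the second one, we compute
\[
\p_{x_i}=s^{-1}\p_{y_i}\quad(i\ge1),\qquad \p_{v_j}=s^{-k}\p_{t_j},\qquad
\p_{x_0}=\p_s-s^{-1}\Big(\sum y_i\p_{y_i}+k\sum t_j\p_{t_j}\Big).
\]
So $\p_{x_0},\dots,\p_{x_m}$ map $s^aA$ into $s^{a-c}A$. Both $\Psi$ and
$\p_{v_j}\Psi=s^k\p_{t_j}G$ lie in $s^{2c}A$, and
$\p_{v_i}\p_{v_j}\Psi=\p_{t_i}\p_{t_j}G$. Hence all the derivatives of $\Psi$
of order at most two lie in $A$. Among them are $\p_{v_j}^2\Psi=t_j$ for
$j\ge1$ and $\p_{v_1}\p_{v_j}\Psi=g_j$ for $j\ge2$, and these generate the
maximal ideal of $o$.

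For the third condition, let $H(T)$ be the characteristic polynomial of
$\Psi$ over $\C(y,u,t)$. Its coefficients lie in $\C[y,u,t]$. Over a point
with $s\ne0$, its roots are the values of $\Psi$ on the fiber of the finite
map $(y,u,t)\colon W\to\A^{m+1+e}$. The difference of two of these values has
the form
\[
s^k\big(\rho'-\rho''+s^k(G'-G'')\big).
\]
Over a small neighborhood of the image of $o$, the functions $\rho$, $G$ and
$u$ are bounded. By the product formula for $\Delta$, we then have
$|\rho'-\rho''|\ge\kappa|s|$ for some constant $\kappa>0$. Since $k\ge2$, the
difference is non-zero when $s$ is small and non-zero. So $H'(\Psi)$ has no
zeros on $W_s$ near $o$.

Now substitute
\[
y_i=x_i/x_0,\qquad u=x_0/\Delta(x_1/x_0,\dots,x_m/x_0),\qquad t_j=v_j/x_0^k
\]
in $H$, and clear denominators using powers of $x_0$ and of the
homogenization of $\Delta$. These factors pull back to functions with no
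zeros on $W_s$, so the resulting polynomial $f$ satisfies the third
condition.

Lemma~\ref{l:isolate} gives a hypersurface $X$, smooth away from the origin,
such that the germ $(Z\times\A^{e+1},o)$ occurs on $N^2(X)$ over the origin.
Since $Z$ is singular at $z$, the origin is a singular point of $X$.
\end{proof}

\begin{thebibliography}{CDLL25b}

\bibitem[CDLL25a]{CDLL25a}
F.~Castillo, D.~Duarte, M.~Leyton-\'Alvarez and A.~Liendo,
\emph{Non-normalized Nash blowup fails to resolve singularities in dimension
three}, arXiv:2511.01772.

\bibitem[CDLL25b]{CDLL25b}
F.~Castillo, D.~Duarte, M.~Leyton-\'Alvarez and A.~Liendo,
\emph{On a computational approach to the Nash blowup problem},
arXiv:2511.17862.

\bibitem[CDLL26]{CDLL26}
F.~Castillo, D.~Duarte, M.~Leyton-\'Alvarez and A.~Liendo,
\emph{Nash blowup fails to resolve singularities in dimensions four and
higher}, Ann. of Math. (2) \textbf{203} (2026), 677--694.

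\bibitem[dFD14]{dFD14}
T.~de Fernex and R.~Docampo, \emph{Jacobian discrepancies and rational
singularities}, J. Eur. Math. Soc. \textbf{16} (2014), 165--199.

\bibitem[GPT14]{GPT14}
P.~D.~Gonz\'alez P\'erez and B.~Teissier, \emph{Toric geometry and the
Semple--Nash modification}, Rev. R. Acad. Cienc. Exactas F\'{\i}s. Nat. Ser.
A Mat. \textbf{108} (2014), 1--48.

\bibitem[GS77]{GS77}
G.~Gonz\'alez-Sprinberg, \emph{\'Eventails en dimension $2$ et transform\'e
de Nash}, Publ. Centre de Math. de l'E.N.S., Paris, 1977.

\bibitem[GS82]{GS82}
G.~Gonz\'alez-Sprinberg, \emph{R\'esolution de Nash des points doubles
rationnels}, Ann. Inst. Fourier \textbf{32} (1982), no.~2, 111--178.

\bibitem[GM12]{GM12}
D.~Grigoriev and P.~D.~Milman, \emph{Nash resolution for binomial varieties
as Euclidean division. A priori termination bound, polynomial complexity in
essential dimension $2$}, Adv. Math. \textbf{231} (2012), 3389--3428.

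\bibitem[Hir83]{Hir83}
H.~Hironaka, \emph{On Nash blowing-up}, Arithmetic and geometry, Vol.~II,
Progr. Math. 36, Birkh\"auser, 1983, 103--111.

\bibitem[KM98]{KM98}
J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties},
Cambridge Tracts in Math. 134, Cambridge University Press, 1998.

\bibitem[Nob75]{Nob75}
A.~Nobile, \emph{Some properties of the Nash blowing-up}, Pacific J. Math.
\textbf{60} (1975), 297--305.

\bibitem[Sem54]{Sem54}
J.~G.~Semple, \emph{Some investigations in the geometry of curve and surface
elements}, Proc. London Math. Soc. (3) \textbf{4} (1954), 24--49.

\bibitem[Spi90]{Spi90}
M.~Spivakovsky, \emph{Sandwiched singularities and desingularization of
surfaces by normalized Nash transformations}, Ann. of Math. (2) \textbf{131}
(1990), 411--491.

\bibitem[Tou68]{Tou68}
J.-C.~Tougeron, \emph{Id\'eaux de fonctions diff\'erentiables. I}, Ann. Inst.
Fourier \textbf{18} (1968), no.~1, 177--240.

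\end{thebibliography}

\end{document}
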